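\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,esint}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}

\begin{document}

\title[Doubling inequalities by finite differences]{Doubling inequalities and nodal sets for periodic elliptic equations by finite differences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a short proof, with better constants, of the doubling inequalities of Kenig, Zhu and Zhuge for elliptic equations with rapidly oscillating periodic coefficients. No homogenization theory is used. The large scales are treated by Caccioppoli's inequality and Newton's finite difference formula, and the planar case by quasisymmetry. The same finite differences give a bound for nodal sets which is polynomial in the initial doubling ratio.
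\end{abstract}

\maketitle

\section{Introduction}

This paper deals with quantitative unique continuation, uniformly in $\e>0$, for the operators
\[
\cL_\e=-\nabla\cdot\big(A(x/\e)\nabla\big)
\]
in $\R^d$, $d\ge2$. The matrix $A$ is real and symmetric, and three conditions on it will be used.
\begin{itemize}
\item Ellipticity: for some $\Lambda\in(0,1]$,
\begin{equation}\label{ell}
\Lambda|\xi|^2\le\langle A(y)\xi,\xi\rangle\le|\xi|^2\qquad(y,\xi\in\R^d).
\end{equation}
\item Periodicity:
\begin{equation}\label{per}
A(y+z)=A(y)\qquad(y\in\R^d,\ z\in\Z^d).
\end{equation}
\item Lipschitz continuity: for some $\gamma\ge0$,
\begin{equation}\label{lip}
|A(x)-A(y)|\le\gamma|x-y|\qquad(x,y\in\R^d).
\end{equation}
\end{itemize}

A doubling inequality bounds the growth of a solution between two small concentric balls in terms of its growth $N$ at the unit scale. The classical inequality of Garofalo and Lin \cite{GL86} degenerates as $\e\to0$. Lin and Shen \cite{LS19} obtained a bound independent of $\e$ by compactness, and three-ball inequalities with error terms followed in \cite{KZ19,AKS20}. Kenig, Zhu and Zhuge \cite[Theorem 1.1]{KZZ21} made the dependence on $N$ explicit. They combined convergence rates in homogenization, the large-scale analyticity theorem of Armstrong, Kuusi and Smart \cite{AKS20}, a frequency function with a large Lipschitz constant, and quasiregular mappings. Later, Armstrong, Kuusi and Smart \cite{AKS21} used large-scale analyticity and correctors of all orders to reach the constant $N^{C\ln\ln N}$ at scales $r\ge C\e\ln N$, and $\exp(N^{C\ln\ln N})$ at all scales.

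Our main purpose is to give an elementary proof of the theorem of Kenig, Zhu and Zhuge. It comes out in the following stronger form.

\begin{theorem}\label{thm.main}
Suppose that \eqref{ell}, \eqref{per} and \eqref{lip} hold, that $\cL_\e u=0$ in $B_1$, and that $N\ge1$.
\begin{itemize}
\item[(i)] Let $d\ge2$ and $\tau>0$. There are $\theta\in(0,1/2)$ and $C>1$, which depend only on $d,\tau,\Lambda,\gamma$, for which
\begin{equation}\label{hyp}
\int_{B_1}u^2\le N\int_{B_\theta}u^2
\end{equation}
implies
\[
\int_{B_r}u^2\le\exp(CN^\tau)\int_{B_{\theta r}}u^2\qquad(0<r<1).
\]
\item[(ii)] Let $d=2$. There is $C>1$, which depends only on $\Lambda$, for which
\begin{equation}\label{hyp2}
\int_{B_1}u^2\le N\int_{B_{1/2}}u^2
\end{equation}
implies
\[
\int_{B_r}u^2\le N^C\int_{B_{r/2}}u^2\qquad(0<r<1).
\]
\end{itemize}
\end{theorem}

In \cite{KZZ21} the constant in (i) is $\exp(\exp(CN^\tau))$. In (ii) it is $\exp(C(\ln N)^2)$, under the stronger hypothesis with $B_{\Lambda/2}$ in place of $B_{1/2}$. Thus Theorem \ref{thm.main} contains their theorem (see Remark \ref{rem.N} for $N$ close to $1$). For $d\ge3$ we do not reach the bound $N^{C(\ln\ln N)^p}$ hoped for there.

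The proof of (i) has two steps, governed by an integer $n\approx\ln N/\ln(1/\theta)$.
\begin{itemize}
\item Step 1: $r\gtrsim n\e$. Finite differences of $u$ with step $\e$ are again solutions, so they satisfy Cauchy estimates. We insert these estimates in Newton's formula for $u$ itself. Two applications of the resulting inequality give doubling at all these scales at once. No correctors, homogenized equation or iteration over scales are needed.
\item Step 2: $r\lesssim n\e$. Only $O(n)$ periods remain. We cross them with a chain of balls on each of which the classical inequality of \cite{GL86} applies. The cost is $\exp(e^{Cn}\ln(2N))$, which is at most $\exp(CN^\tau)$ if $\theta$ is small.
\end{itemize}
The Cauchy estimates in Step 1 go back to Moser and Struwe \cite{MS92} and appear in \cite[Lemma 3.1]{AKS20}, as the first step towards large-scale analyticity. Our observation is that this first step already suffices. Polynomial interpolation was used for unique continuation of discrete harmonic functions by Guadie and Malinnikova \cite{GM13}.

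For (ii) we start, as in \cite{AE08,KZZ21}, from the representation of $u$ as a harmonic function composed with a quasiconformal map. Those papers use the H\"older distortion of this map. We use its quasisymmetry, which is scale invariant, and then neither \eqref{per} nor \eqref{lip} is needed. This observation may well be known to specialists.

The method also applies to the nodal set $Z(u)=\{u=0\}$, whose $(d-1)$-dimensional Hausdorff measure was first bounded uniformly in $\e$ in \cite{LS19}.

\begin{theorem}\label{thm.nodal}
Suppose that \eqref{ell}, \eqref{per} and \eqref{lip} hold. If $u\not\equiv0$, $\cL_\e u=0$ in $B_2$ and $\int_{B_2}u^2\le N\int_{B_1}u^2$, then
\[
H^{d-1}\big(Z(u)\cap B_{1/2}\big)\le N^C,
\]
with $C$ depending only on $d,\Lambda,\gamma$.
\end{theorem}

This contains \cite[Theorem 1.2]{KZZ21}, where the bounds are $\exp(CN^\alpha)$, $\alpha>8$, for $d\ge3$ and $\exp(C(\ln N)^2)$ for $d=2$. We show that every zero of $u$ is close to a sign change of $u$ on the lattice $\e\Z^d$. The sign changes are counted with Jensen's formula, as zeros are in the analytic case \cite{DF88,L91}. This replaces the harmonic approximation, the stratification of critical sets and the iteration in \cite{KZZ21}. Like that paper, we use Logunov's bound \cite{L18} below the scale $\e$.

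Sections \ref{sec.diff} and \ref{sec.lip} prepare Steps 1 and 2, and Section \ref{sec.proof} completes the proof of Theorem \ref{thm.main}. Section \ref{sec.nodal} is needed only for Theorem \ref{thm.nodal}. Solutions are real, square integrable weak solutions. We write
\[
I(x,r)=\int_{B_r(x)}u^2,\qquad
\norm{u}_{x,r}=\Big(\fint_{B_r(x)}u^2\Big)^{1/2},\qquad
\norm{u}_r=\norm{u}_{0,r}.
\]
We freely use Caccioppoli's inequality, the maximum principle, Harnack's inequality and the local bound $\sup_{B_{r/2}(x)}|u|\le C\norm{u}_{x,r}$. These require only \eqref{ell}; see \cite[Chapter 8]{GT}. The positive constants $c,C$ may change at each occurrence, and never depend on $\e$, $u$ or $N$.

\section{Finite differences}\label{sec.diff}

In this section $A$ is measurable and satisfies \eqref{ell} and \eqref{per}, and constants depend only on $d$ and $\Lambda$. We prove the following doubling inequality at large scales.

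\begin{theorem}\label{thm.large}
There is $C_1\ge2$ with the following property. Let $\cL_\e u=0$ in $B_1$. Suppose that $\theta\in(0,1)$, $M>0$ and the integer $n\ge1$ satisfy
\[
\norm{u}_1\le M\norm{u}_\theta,\qquad M(C_1\theta)^n\le\tfrac12 .
\]
Then
\[
\norm{u}_r\le2\Big(\frac{C_1r}{t}\Big)^n\norm{u}_t
\qquad\text{whenever } C_1n\e\le t\le\theta \text{ and } t\le r\le1.
\]
\end{theorem}

We need two lemmas. For $e\in\{\pm e_1,\dots,\pm e_d\}$ put $D_ev(x)=v(x+\e e)-v(x)$, and let $D^k$ denote any product of $k$ such operators. The first lemma is the estimate of \cite{MS92} and \cite[Lemma 3.1]{AKS20} mentioned above.

\begin{lemma}\label{lem.cauchy}
There is $C_0\ge2$ such that, if $\cL_\e u=0$ in $B_t$ and $0\le k\le t/(8\e)$, then
\[
\sup_{B_{t/2}}|D^ku|\le C_0^{k+1}\,k!\,(\e/t)^k\norm{u}_t.
\]
\end{lemma}

\begin{proof}
If $v$ is a solution in $B_\rho$, then by \eqref{per} so is $D_ev$ in $B_{\rho-\e}$. For $2\e\le\delta<\rho$, Caccioppoli's inequality gives
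\[
\norm{D_ev}_{L^2(B_{\rho-\delta})}\le\e\norm{\nabla v}_{L^2(B_{\rho-\delta/2})}\le\frac{C\e}{\delta}\norm{v}_{L^2(B_\rho)}.
\]
For $k\ge1$, use this $k$ times with $\delta=t/(4k)$ to get
\[
\norm{D^ku}_{L^2(B_{3t/4})}\le(Ck\e/t)^k\norm{u}_{L^2(B_t)}.
\]
Now apply the local bound to the solution $D^ku$, and note that $k^k\le 3^kk!$. The case $k=0$ is the local bound itself.
\end{proof}

\begin{lemma}\label{lem.newton}
There is $C_1\ge2$ such that, if $\cL_\e u=0$ in $B_1$, $n\ge1$ is an integer and $C_1n\e\le t\le r\le1$, then
\begin{equation}\label{key}
\norm{u}_r\le(C_1r)^n\big(t^{-n}\norm{u}_t+\norm{u}_1\big).
\end{equation}
\end{lemma}

\begin{proof}
Take $C_1\ge8\sqrt d$ large. If $r>1/2$, then $\norm{u}_r\le2^{d/2}\norm{u}_1$ and we are done. So let $r\le1/2$ and $y\in B_r$. Round the coordinates of $y/\e$ towards zero to obtain $z\in\Z^d$, and put $x=y-\e z$. Then $|x|<\sqrt d\,\e\le t/2$. Write $z=e^1+\dots+e^p$, where the $e^j$ are signed coordinate vectors and $p=\sum_i|z_i|\le\sqrt d\,r/\e$. Every point $x+\e\sum_{j\in J}e^j$, $J\subset\{1,\dots,p\}$, has its $i$th coordinate between $0$ and $y_i$, so it lies in $B_r$.

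For $S\subset\{1,\dots,p\}$ let $D_S=\prod_{j\in S}D_{e^j}$. Translation by $\e z$ is the operator $\prod_j(1+D_{e^j})=\sum_SD_S$. Group the sets with at least $n$ elements according to their $n$ smallest elements. This gives Newton's formula with remainder,
\[
\prod_{j=1}^p(1+D_{e^j})=\sum_{|S|<n}D_S+\sum_{|S|=n}D_S\prod_{j>\max S}(1+D_{e^j}).
\]
Applied to $u$ at $x$, it reads
\[
u(y)=\sum_{|S|<n}D_Su(x)+\sum_{|S|=n}D_Su(x_S),\qquad x_S=x+\e\sum_{j>\max S}e^j\in B_{1/2}.
\]
There are at most $p^k/k!$ sets with $k$ elements. We use Lemma \ref{lem.cauchy} in $B_t$ for the first sum and in $B_1$ for the second. The factorials cancel, and
\[
|u(y)|\le C_0\sum_{k=0}^{n-1}\Big(\frac{C_0\sqrt d\,r}{t}\Big)^k\norm{u}_t+C_0\big(C_0\sqrt d\,r\big)^n\norm{u}_1.
\]
Since $r\ge t$, the geometric sum is at most $(C_0\sqrt d\,r/t)^n$. Hence \eqref{key} holds if $C_1\ge C_0^2\sqrt d$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.large}]
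By \eqref{key} with $r=\theta$,
\[
\norm{u}_1\le M\norm{u}_\theta\le\tfrac12\big(t^{-n}\norm{u}_t+\norm{u}_1\big).
\]
Hence $\norm{u}_1\le t^{-n}\norm{u}_t$. Substitute this in \eqref{key}.
\end{proof}

\begin{remark}
An estimate like \eqref{key}, derived from large-scale analyticity, lies behind the three-ball theorem of \cite{AKS20}. Iterating that theorem, as in \cite{KZZ21}, raises the doubling constant to a power greater than $1$ at every scale. We avoid the loss by keeping the outer radius equal to $1$, as is customary when doubling is deduced from a Carleman estimate (see, e.g., \cite{B12}). For a fixed $\theta\le1/(2C_1)$ and $M\ge2$, Theorem \ref{thm.large} gives the doubling constant $M^C$ at all scales $r\ge C\e\ln M$. Whether $M^{C\ln\ln M}$ can be reduced to $M^C$ in this range was asked in \cite{AKS21}.
\end{remark}

\section{Large Lipschitz constants}\label{sec.lip}

In this section we drop periodicity and consider
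\begin{equation}\label{eqL}
\nabla\cdot(A\nabla u)=0,\qquad |A(x)-A(y)|\le L|x-y|,\qquad L\ge1,
\end{equation}
where $A$ is symmetric and satisfies \eqref{ell}. Constants depend only on $d$ and $\Lambda$.

We use the classical doubling inequality of Garofalo and Lin \cite{GL86}, and only on balls where the rescaled Lipschitz constant is at most $1$. It provides $K=K(d,\Lambda)\ge2$ such that, if $u$ solves \eqref{eqL} in $B_{Kh}(x)$ and $KhL\le1$, then
\begin{equation}\label{GL}
I(x,h)^K\,I(x,r)\le\big(K\,I(x,Kh)\big)^K\,I(x,r/2)\qquad(0<r\le h).
\end{equation}
This is the almost monotonicity of the doubling index. It is stated with suprema in \cite[Section 2.3]{LM18}, and the local bound converts that form to \eqref{GL}.

Estimate \eqref{small} below is essentially \cite[Lemma 3.2]{KZZ21}, where it is proved by following $L$ through the computation of the frequency function. The usual chain of balls gives it directly.

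\begin{lemma}\label{lem.chain}
Let $u\not\equiv0$ solve \eqref{eqL} in $B_1$, with $I(0,1)\le M\,I(0,1/2)$ and $M\ge2$. Put $h=1/(2KL)$. Then
\begin{align}
I(0,1)&\le M^{e^{CL}}I(x,h)&&(x\in B_{1/2}),\label{chain}\\
I(0,r)&\le M^{e^{CL}}I(0,r/2)&&(0<r\le1).\label{small}
\end{align}
\end{lemma}

\begin{proof}
For $x\in B_{1/2}$ put $\delta(x)=I(x,h)/(K\,I(0,1))<1$. Since $B_{Kh}(x)\subset B_1$, \eqref{GL} gives
\begin{equation}\label{GL2}
I(x,r/2)\ge\delta(x)^KI(x,r)\qquad(0<r\le h).
\end{equation}
If $|x-y|\le h/2$, then $B_{h/2}(x)\subset B_h(y)$, so the case $r=h$ yields $\delta(y)\ge\delta(x)^{K+1}$. Covering $B_{1/2}$ by $Ch^{-d}$ balls of radius $h$, we find $x_0\in B_{1/2}$ with $\delta(x_0)\ge ch^d/M\ge M^{-CL}$. Any $x\in B_{1/2}$ is reached from $x_0$ along a segment in at most $CL$ steps of length at most $h/2$. Therefore
\[
\delta(x)\ge\delta(x_0)^{(K+1)^{CL}}\ge M^{-e^{CL}},
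\]
which proves \eqref{chain}. For $r\le h$, \eqref{small} now follows from \eqref{GL2}. For $r>h$ it follows from $I(0,r/2)\ge I(0,h/2)\ge\delta(0)^{K+1}I(0,1)$.
\end{proof}

\section{Proof of Theorem \ref{thm.main}}\label{sec.proof}

We may assume that $u\not\equiv0$.

\begin{proof}[Proof of Theorem \ref{thm.main} (i)]
Let $\theta\le1/(2C_1)$. It will be fixed at the end, and until then no constant depends on it. Put
\[
n=\Big\lceil\frac{\ln(2N)}{\ln(1/(C_1\theta))}\Big\rceil,\qquad t_0=\min\{\theta,\,C_1n\e\}.
\]
Then $N(C_1\theta)^n\le1/2$, and \eqref{hyp} gives $\norm{u}_1\le N\norm{u}_\theta$. So Theorem \ref{thm.large} applies with $M=N$.

\textbf{Step 1:} $2t_0\le r\le1$. If $r\ge2\theta$, then $I(0,r)\le N\,I(0,r/2)$ by \eqref{hyp}. Otherwise $C_1n\e=t_0\le r/2<\theta$, and Theorem \ref{thm.large} gives $\norm{u}_r\le2(2C_1)^n\norm{u}_{r/2}$. Since $n\le1+\log_2(2N)$, in both cases
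\begin{equation}\label{step1}
I(0,r)\le(2N)^C\,I(0,r/2).
\end{equation}

\textbf{Step 2:} $0<r\le2t_0$. The function $u(2t_0x)$ solves \eqref{eqL} in $B_1$, with the matrix $A(2t_0x/\e)$ and $L=1+2C_1\gamma n$. By \eqref{step1} at the radius $2t_0$, it satisfies the hypothesis of Lemma \ref{lem.chain} with $M=(2N)^C$. Thus \eqref{small} and \eqref{step1} together give
\begin{equation}\label{all}
I(0,r)\le\exp\big(e^{C_2n}\ln(2N)\big)\,I(0,r/2)\qquad(0<r\le1),
\end{equation}
where $C_2$ depends only on $d,\Lambda,\gamma$.

Now fix $\theta$ so small that $\ln(1/(C_1\theta))\ge2C_2/\tau$. Then
\[
e^{C_2n}\ln(2N)\le e^{C_2}(2N)^{\tau/2}\ln(2N)\le CN^\tau,
\]
and $\lceil\log_2(1/\theta)\rceil$ applications of \eqref{all} finish the proof.
\end{proof}

For $d=2$ we use two classical facts, which need only \eqref{ell}. The first is the Stoilow factorization: a solution $u\in H^1(B_R)$ can be written as $u=w\circ\chi$, where $w$ is harmonic in $B_1$ and $\chi$ is a quasiconformal homeomorphism of $B_R$ onto $B_1$, with $\chi(0)=0$ and dilatation bounded in terms of $\Lambda$. See \cite[Section 2]{AE08} or \cite[Chapters 5 and 16]{AIM09}. The second is that $\chi$, extended by reflection to a quasiconformal homeomorphism of the plane, is quasisymmetric \cite[Theorem 3.5.3]{AIM09}. In particular, there is $\eta=\eta(\Lambda)>1$ such that
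\begin{equation}\label{qs}
|x-z|\le4|y-z|\quad\Longrightarrow\quad|\chi(x)-\chi(z)|\le\eta\,|\chi(y)-\chi(z)|.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm.main} (ii)]
Take $R=3/4$. For $0<r\le1/2$ put $\rho=\max_{|x|\le r}|\chi(x)|$. Then
\begin{equation}\label{balls}
\rho\le1-1/\eta,\qquad B_{\rho/\eta}\subset\chi(B_{r/4}).
\end{equation}
Indeed, for $|y|\le1/2$ and $|z|=3/4$, \eqref{qs} with $x=0$ gives $|\chi(y)-\chi(z)|\ge1/\eta$. As $\chi(z)$ runs over the unit circle, the first assertion follows. For the second, \eqref{qs} with $z=0$ gives $|\chi(y)|\ge\rho/\eta$ whenever $|y|\ge r/4$.

Let $\sigma=1-1/(2\eta)$. By the local bound, \eqref{hyp2} and \eqref{balls},
\[
\norm{w}_1\le\sup_{B_{3/4}}|u|\le C\sqrt N\sup_{B_{1/2}}|u|\le C\sqrt N\sup_{B_{1-1/\eta}}|w|\le C\sqrt N\norm{w}_\sigma .
\]
Since $w$ is harmonic, $\norm{w}_s^2$ is a power series in $s$ with nonnegative coefficients, so its logarithm is convex in $\ln s$. Hence $\norm{w}_s\le C\sqrt N\norm{w}_{\sigma s}$ for all $s\le1$. Fix $j=j(\Lambda)$ with $\sigma^j\le1/\eta$, and use this inequality $j+1$ times. With \eqref{balls} we obtain
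\[
\norm{u}_r\le\sup_{B_\rho}|w|\le C\norm{w}_{\rho/\sigma}\le(2N)^C\norm{w}_{\sigma^j\rho}\le(2N)^C\sup_{B_{r/4}}|u|\le(2N)^{C}\norm{u}_{r/2}.
\]
For $1/2<r<1$, the case $r=1/2$ gives
\[
I(0,r)\le N\,I(0,1/2)\le(2N)^CI(0,1/4)\le(2N)^CI(0,r/2).
\]
Finally, $2N\le N^C$ by the next remark.
\end{proof}

\begin{remark}\label{rem.N}
In any dimension, \eqref{hyp2} and $u\not\equiv0$ force $N\ge1+c$, with $c=c(d,\Lambda)$. Indeed, the maximum principle and the local bound give
\[
I(0,1/2)\le C\max_{\partial B_{3/4}}u^2\le C\int_{B_1\setminus B_{1/2}}u^2\le C(N-1)\,I(0,1/2).
\]
Consequently $2N\le N^C$, and $N^C\le\exp(C'(\ln N)^2)$ with $C'=C/\ln(1+c)$.
\end{remark}

\section{Upper bounds for nodal sets}\label{sec.nodal}

\subsection{Small scales}
We recall Logunov's theorem \cite{L18}; for Lipschitz coefficients see also \cite[Section 3.1]{LM18}, \cite{GR17} and \cite[Theorem 6.3]{G22}. We may take $K=K(d,\Lambda)$ in \eqref{GL} so large that the following holds. If $u\not\equiv0$ solves \eqref{eqL} in $B_{Kh}(x)$, $KhL\le1$, and $I(x,Kh)\le M\,I(x,h)$ with $M\ge2$, then
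\begin{equation}\label{logunov}
H^{d-1}\big(Z(u)\cap B_h(x)\big)\le C(\ln M)^\beta h^{d-1},
\end{equation}
where $C$ and $\beta$ depend only on $d$ and $\Lambda$.

\begin{lemma}\label{lem.nodalL}
Under the hypotheses of Lemma \ref{lem.chain},
\[
H^{d-1}\big(Z(u)\cap B_{1/2}\big)\le(e^L\ln M)^C.
\]
\end{lemma}

\begin{proof}
Cover $B_{1/2}$ by $CL^d$ balls $B_h(x)$ with $x\in B_{1/2}$. By \eqref{chain}, estimate \eqref{logunov} holds on each of them with $M^{e^{CL}}$ in place of $M$.
\end{proof}

\subsection{Large scales}
The next lemma says that the lattice detects the maximum of a solution, up to an exponentially small error.

\begin{lemma}\label{lem.lattice}
Let $u$ be a bounded solution of $\cL_\e u=0$ in $B_{2r}(x)$, where $r\ge2\sqrt d\,\e$. Then
\[
\sup_{B_r(x)}u\le\max_{\e\Z^d\cap B_{2r}(x)}u+Ce^{-cr/\e}\sup_{B_{2r}(x)}|u|.
\]
\end{lemma}

\begin{proof}
Let $b$ be the maximum on the right. Put $s=2\sqrt d\,\e$ and $S(\rho)=\sup_{B_\rho(x)}u-b$. Suppose that $y\in B_\rho(x)$ and $\rho+s\le2r$. The solution $b+S(\rho+s)-u$ is nonnegative in $B_s(y)$, and it is at least $S(\rho+s)$ at a lattice point of $B_{s/2}(y)$. By Harnack's inequality it is at least $c_0S(\rho+s)$ at $y$, where $c_0=c_0(d,\Lambda)\in(0,1)$. Thus $S(\rho)\le(1-c_0)S(\rho+s)$. Use this $\lfloor r/s\rfloor$ times, starting from $\rho=r$, and note that $S\le2\sup_{B_{2r}(x)}|u|$.
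\end{proof}

A \emph{sign change} of a function $f$ on a grid is a pair of nearest neighbors $z,z'$ with $f(z)f(z')\le0$. A \emph{line} of the grid is always parallel to a coordinate axis.

\begin{lemma}\label{lem.jensen}
Let $m\ge1$, and let $f\not\equiv0$ be a function on $G=\{0,\dots,m\}^d$. Suppose that on each line of $G$ the values of $f$ are $F(0),\dots,F(m)$, for a real polynomial $F$ with $|F|\le1$ on the complex disc $|\zeta|\le5m$. Then the number of sign changes of $f$ is at most
\[
Cm^{d-1}\Big(1+\ln\frac1{\max_G|f|}\Big),\qquad C=C(d).
\]
\end{lemma}

\begin{proof}
Put $\varphi=\min\{m,\,1+\ln(1/|f|)\}$. Fix a line, and let $\lambda\ge1$ be the minimum of $\varphi$ on it. We claim that
\begin{itemize}
\item[(a)] the line has at most $C\lambda$ sign changes;
\item[(b)] the mean of $\varphi$ over the line is at most $C\lambda$.
\end{itemize}
Both are clear if $\lambda=m$. Otherwise $\lambda=1+\ln(1/|F(j_0)|)$ for some $j_0\in\{0,\dots,m\}$. Let $a_1,\dots,a_q$ be the zeros of $F$ in the disc $\Delta=\{|\zeta-j_0|<2m\}$, with multiplicity. Jensen's formula in the concentric disc of radius $4m$ gives $q\le\lambda/\ln2$. There are at most $2q$ sign changes, so (a) holds.

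Let $g$ be $F$ divided by the Blaschke product for $\Delta$ with zeros $a_1,\dots,a_q$. Then $\ln(1/|g|)$ is harmonic and nonnegative in $\Delta$, and at most $\lambda$ at $j_0$. By Harnack's inequality it is at most $3\lambda$ on $[0,m]$. The $i$th Blaschke factor has modulus at least $|\zeta-a_i|/(4m)$. Therefore, at the $j$th point of the line,
\[
\varphi\le1+3\lambda+\sum_{i=1}^q\min\Big\{m,\,\ln\frac{4m}{|j-a_i|}\Big\}.
\]
The $(l+1)$th nearest integer to $a_i$ is at distance at least $l/2$. So the sum of the $i$th term over $0\le j\le m$ is at most $m+\sum_{l=1}^m\ln(8m/l)\le Cm$. This proves (b).

By (b), the mean of $\varphi$ over a line is at most $C$ times its value at any point of that line. Starting from a minimum point of $\varphi$ and averaging in the $d$ directions in turn, we find that the mean of $\varphi$ over $G$ is at most $C^d\min_G\varphi$. By (a), the number of sign changes in each direction is at most $C(m+1)^{d-1}$ times this mean.
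\end{proof}

\subsection{Proof of Theorem \ref{thm.nodal}}
By Remark \ref{rem.N} we may replace $N$ by a fixed power of it and assume $N\ge3$. Normalize $I(0,2)=1$, so that $\norm{u}_{x,1}\le C$ for $x\in B_1$. If $\e\ln N\ge c$ for a fixed $c>0$, the theorem follows from Lemma \ref{lem.nodalL}, applied to $u(2x)$ with $M=N$ and $L=1+2\gamma/\e\le C\ln N$. We may therefore assume that $\e\ln N$ is smaller than any given positive constant depending on $d,\Lambda,\gamma$. Fix $\theta=1/(2C_1)\le1/4$. The results of Section \ref{sec.diff} hold with any center, since translates of $A$ satisfy \eqref{ell} and \eqref{per}.

\textbf{Step 1:} \emph{doubling at every center.} Suppose that $x\in B_1$ and $\norm{u}_{x,\theta}\ge N^{-a}$ for a constant $a\ge1$. Then Theorem \ref{thm.large} applies in $B_1(x)$ with $M=CN^a$ and some $n\le Ca\ln N$. With $r=\theta$ and $t=\theta/2$ it gives $\norm{u}_{x,\theta/2}\ge N^{-Ca}$. Hence $\norm{u}_{y,\theta}\ge N^{-Ca}$ for $|y-x|\le\theta/2$. Since $I(0,1)\ge1/N$, some $x\in B_1$ satisfies $\norm{u}_{x,\theta}\ge N^{-C}$, and a bounded number of such steps leads to any other point of $B_1$. Applying Theorem \ref{thm.large} once more, we obtain an integer $1\le n\le C\ln N$ such that, for all $x\in B_1$,
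\begin{equation}\label{every}
\norm{u}_{x,\theta}\ge N^{-C},\qquad
\norm{u}_{x,r}\le2\Big(\frac{C_1r}t\Big)^n\norm{u}_{x,t}\quad(C_1n\e\le t\le\theta,\ t\le r\le1).
\end{equation}

\textbf{Step 2:} \emph{both signs occur on the lattice near a zero.} Put $\ell=C_3n\e$, with $C_3$ large. Let $x\in Z(u)\cap B_{1/2}$, $\ell\le r\le\theta$ and $S=\sup_{B_r(x)}u$. The solution $S-u$ is nonnegative in $B_r(x)$ and equals $S$ at $x$. Harnack's inequality therefore gives $\norm{u}_{x,r/2}\le CS$. By \eqref{every},
\[
\sup_{B_{2r}(x)}|u|\le C\norm{u}_{x,4r}\le C^nS,
\]
with $C$ independent of $C_3$. Since $r/\e\ge C_3n$, we can fix $C_3$ so that the error term in Lemma \ref{lem.lattice} is at most $S/2$. The same argument applies to $-u$, so for both signs
\begin{equation}\label{signs}
\max_{\e\Z^d\cap B_{2r}(x)}(\pm u)\ge c\norm{u}_{x,r/2}>0\qquad(\ell\le r\le\theta).
\end{equation}

\textbf{Step 3:} \emph{counting the sign changes.} Put $\rho=\min\{\theta,\,1/(72\sqrt d\,C_0)\}$ and $t=3\sqrt d\,\ell$. We may assume that $t\le\rho$. Fix $x_0\in Z(u)\cap B_{1/2}$. It suffices to bound the measure of
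\[
Z_0=Z(u)\cap B_{1/2}\cap B_\rho(x_0),
\]
since a bounded number of such sets cover $Z(u)\cap B_{1/2}$. Let $m=\lfloor6\rho/\e\rfloor$. Choose $z_0\in\e\Z^d$ so that the grid $G=z_0+\e\{0,\dots,m\}^d$ contains all lattice points of $x_0+[-3\rho,3\rho]^d$. Note that $G\subset B_1$.

On a line $\{z+j\e e_i:0\le j\le m\}$ of $G$, the values of $u$ are $F(0),\dots,F(m)$, where
\[
F(\zeta)=\sum_{k=0}^m\binom{\zeta}{k}D_{e_i}^ku(z)
\]
is Newton's interpolation polynomial. For $|\zeta|\le5m$ and $k\le m$ we have $|\binom\zeta k|\le(6m)^k/k!$. As $m\le1/(8\e)$, Lemma \ref{lem.cauchy} in $B_1(z)$ gives
\[
|F(\zeta)|\le C\sum_{k=0}^m(6C_0m\e)^k\le C\sum_{k\ge0}2^{-k}=:C_4.
\]
Moreover $\max_G|u|\ge N^{-C}$, by \eqref{signs} at $x_0$ with $r=\rho$ and by \eqref{every}. Lemma \ref{lem.jensen}, applied to $u/C_4$, shows that $u$ has at most $C\e^{1-d}\ln N$ sign changes on $G$.

Now let $x\in Z_0$. The lattice points of $x+[-2\ell,2\ell]^d$ form a connected subgrid of $G$, on which $u$ takes both signs by \eqref{signs}. So this subgrid contains a sign change. It follows that $Z_0$ is covered by $C\e^{1-d}\ln N$ balls $B_t(z)$ with $z\in G$. For each of them, \eqref{every} allows us to apply Lemma \ref{lem.nodalL} to $u(z+2t\,\cdot)$, with $M=C^n$ and $L=1+2\gamma t/\e\le Cn$. This gives
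\[
H^{d-1}\big(Z(u)\cap B_t(z)\big)\le e^{Cn}t^{d-1}\le N^C\e^{d-1}.
\]
Summing over the balls, we obtain $H^{d-1}(Z_0)\le N^C$. \qed

\end{document}
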